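# The Tempered Spectrum of Kleinian Manifolds of Arbitrary Rank

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Geometric preparations
3. Analytic preparations
4. Constant terms of smooth vectors
5. The abstract decomposition of $L^2(\Gamma\backslash G)$
6. Wave packets and comparison with $L^2(G)$
7. Restriction and extension
8. Invariant distributions vanishing on $\Omega$
9. The Plancherel theorem and the joint spectrum

## 1 Introduction

Let $G=KAN$ be a connected, non-compact, linear real semisimple Lie group of any real rank, with minimal parabolic subgroup $P=MAN$ and Weyl group $W$. Put $X:=G/K$ and $\partial X:=G/P$. We call a torsion-free discrete subgroup $\Gamma\subset G$ *Kleinian* if it acts properly discontinuously on some non-empty open set $\Omega\subset\partial X$. We then write $Y:=\Gamma\backslash X$ and $B:=\Gamma\backslash\Omega$. The subject of this paper is the contribution of the unitary principal series to $L^2(\Gamma\backslash G)$.

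For convex-cocompact groups in rank one, Bunke and Olbrich [BO] showed that this contribution is absolutely continuous away from the parameter $0$. They also identified its multiplicity spaces with $L^2$-spaces over $B$. Their proof depends on the meromorphic continuation of Eisenstein series and on the compactness of $\Gamma\backslash(X\cup\Omega)$. We show that the spectral type is determined, in every rank, by the single condition $\Omega\neq\emptyset$.

The algebra $\mathbb D(X)$ of invariant differential operators has a joint spectral decomposition on $L^2(Y)$, with parameter $\lambda\in\mathfrak a_{\mathbb C}^*/W$. Let $L^2(Y)_{temp}$ be the spectral subspace of $i\mathfrak a^*/W$. Theorem 9.3 states that for every Kleinian group there is a unitary equivalence of $\mathbb D(X)$-modules
$$L^2(Y)_{temp}\ \cong\ L^2(X)\ .$$
Thus the tempered joint spectrum is all of $i\mathfrak a^*/W$, has infinite multiplicity, and has neither a point part nor a singular continuous part. The group $\Gamma$ need not be finitely generated, $B$ need not be compact, and there is no restriction on the growth of $\Gamma$. In particular, $L^2(\Gamma\backslash G)$ may be non-tempered, so that the sums defining Eisenstein series need not converge on the unitary axis.

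Theorem 9.1 is the corresponding Plancherel theorem for all principal series representations $\pi^{\sigma,\lambda}$ with $\sigma\in\hat M$ and $\lambda\in i\mathfrak a^*$ regular. For almost all parameters it provides an isometry $ext$ from the square-integrable sections over $B$ into the multiplicity space. The Weyl translates of its range span that space.

Theorem 9.2 adds asymptotic completeness. Under a cocompactness assumption, which in rank one is exactly that of [BO], the map $ext$ is onto and the scattering matrices are unitary. This assumption holds, for instance, for every Anosov subgroup which is a free group.

Kleinian groups are plentiful. They include all torsion-free discrete subgroups of $SL(n,\mathbb R)$ preserving a properly convex domain in projective space. By Kapovich–Leeb–Porti [KLP] they also include all torsion-free $P$-Anosov subgroups, and more generally all torsion-free regular antipodal subgroups, as soon as $X$ has a factor not of type $A_1$, $B_2$ or $G_2$. See also Guichard–Wienhard [GW].

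Related results were obtained earlier for

- geometrically finite real hyperbolic manifolds, by Patterson [P], Lax–Phillips [LP] and Guillarmou–Mazzeo [GM];
- the position of the spectrum as a set, and temperedness, in higher rank, by Edwards–Oh [EO] and Lutsko–Weich–Wolf [LWW];
- the resonances of Weyl chamber flows of Anosov subgroups, by Guedes Bonthonneau–Lefeuvre–Weich [GLW];
- the absence of tempered joint *eigenvalues* in higher rank, by Weich–Wolf [WW].

The last paper is the closest to ours. It assumes a wandering boundary point in either the geodesic or the maximal Satake compactification. In the first case $\Gamma$ is Kleinian, so we exclude the whole singular spectrum under the same hypothesis. In the second case singular continuous spectrum can occur (Section 9).

Our argument involves no meromorphic continuation. A neighbourhood of a point of $\Omega$ at infinity embeds into $\Gamma\backslash G$. Hence certain families of vectors have the same scalar products in $L^2(\Gamma\backslash G)$ and in $L^2(G)$. In Section 6 we move these vectors to infinity with the unitary group generated by a suitable central element of the enveloping algebra. In the limit we obtain an identity between the unknown Plancherel measure and that of Harish-Chandra. A local uniqueness theorem for boundary values shows that this identity sees the entire regular principal series.

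The comparison of Plancherel forms through constant terms is an idea of Bernstein, developed for spherical spaces in [SV] and [DKKS]. Unlike there, our multiplicities are infinite, and we control the limit by Cook's method [C]. Scattering with one channel for each Weyl chamber goes back to Semenov-Tian-Shansky [S]. The uniqueness argument is modelled on van den Ban–Schlichtkrull [BS2].

Uniqueness also reduces completeness to one simple root at a time. The remaining rank one problem lives on a foliated manifold and is elliptic only along the leaves. In Section 8 we obtain the missing transversal regularity from an inequality of Lasota–Yorke type. We then apply Green's formula as in [BO].

Three things are not done here. We do not describe the non-tempered spectrum. We do not treat the series attached to non-minimal cuspidal parabolic subgroups, or singular $\lambda$ for $\sigma\ne1$; these do not contribute to $L^2(Y)_{temp}$. Finally, $ext$ is constructed only for almost all $\lambda$.

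## 2 Geometric preparations

Let $\Delta$ be the set of simple roots, $\mathfrak a^+$ the open positive chamber, $\rho$ the usual half sum, $\theta$ the Cartan involution, and $\bar N:=\theta N$. Compact groups have mass one, and $dg=a^{2\rho}dk\,da\,dn$. We say that $H\in\mathfrak a$ is *deep* if $\min_{\alpha\in\Delta}\alpha(H)$ is sufficiently large. The preimage in $G$ of $U\subset\partial X$ is denoted by $\tilde U$.

We fix a Kleinian group $\Gamma$ together with $\Omega$. Being torsion-free, $\Gamma$ acts freely on $\Omega$. A non-empty open set $U\subset\Omega$ is called *wandering* if its $\Gamma$-translates are pairwise disjoint. For a function $f$ on $G$ put $f_\Gamma(g):=\sum_{\gamma\in\Gamma}f(\gamma g)$.

**Lemma 2.1** *Let $U$ be wandering. There is an open, right $K$-invariant set $D\subset G$ with the following properties.*

1. *The map $f\mapsto f_\Gamma$ is an isometry of $L^2(D)$ into $L^2(\Gamma\backslash G)$.*
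2. *If $S\subset\tilde U$ is compact, then $Se^H\subset D$ for all deep $H$.*

*Proof.* Let $\mathsf m$ be the $K$-invariant probability measure on $\partial X$, and set
$$D:=\{g\in G\mid (g_*\mathsf m)(U)>1/2\}\ .$$
Two disjoint sets cannot both have mass greater than $1/2$. So the $\Gamma$-translates of $D$ are disjoint, which gives 1.

There is a neighbourhood $U_0$ of $eP$ with $SU_0\subset U$. The cell $\bar NP/P$ has full measure, and $e^H$ contracts it to $eP$ as $H$ becomes deep. Hence $(e^H_*\mathsf m)(U_0)>1/2$ for deep $H$. This gives 2. $\Box$

For $\alpha\in\Delta$ let $G_\alpha$ be the connected subgroup whose Lie algebra is generated by the root spaces of $\pm\alpha$. It is simple of real rank one. Let $H_\alpha\in\mathfrak a$ be the element of this Lie algebra with $\alpha(H_\alpha)=1$, and put $a_r:=\exp(rH_\alpha)$. Let $N_\alpha$ be the unipotent radical of the parabolic subgroup $P_\alpha:=G_\alpha P$. Set $K_\alpha:=K\cap P_\alpha$ and $A_\alpha:=\exp(\ker\alpha)$.

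The space $X_\alpha:=P_\alpha/K_\alpha A_\alpha N_\alpha$ is the symmetric space of $G_\alpha$. We denote its origin by $o$. Its sphere at infinity is $F_\alpha:=P_\alpha/P$, and $P_\alpha$ acts smoothly on the closed ball $\bar X_\alpha=X_\alpha\cup F_\alpha$. The total space of the bundle
$$\varpi_\alpha:G\times_{P_\alpha}\bar X_\alpha\longrightarrow G/P_\alpha$$
is a compact manifold with boundary $\partial X$. We call the fibres of $\varpi_\alpha|_{\partial X}$ the *$\alpha$-spheres*. The groups $P_\alpha$ generate $G$. Therefore a non-empty subset of $\partial X$ which is a union of $\alpha$-spheres for every $\alpha\in\Delta$ is all of $\partial X$.

**Definition 2.2** *Put $O_\alpha:=\varpi_\alpha(\Omega)$ and $\Omega_\alpha:=\Omega\cup(\varpi_\alpha^{-1}(O_\alpha)\setminus\partial X)$. We call $(\Gamma,\Omega)$ wall-cocompact if $\Gamma$ acts properly discontinuously and cocompactly on $\Omega_\alpha$ for all $\alpha\in\Delta$.*

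In rank one we have $\Omega_\alpha=X\cup\Omega$, so this is the assumption of [BO]. It will be needed only for completeness.

**Lemma 2.3** *Let $(\Gamma,\Omega)$ be wall-cocompact and $\alpha\in\Delta$. There is a compact set $C\subset O_\alpha$ with $\Gamma\,\mathrm{int}(C)=O_\alpha$ and the following property. For each $x\in\partial X\setminus\Omega$ lying over $O_\alpha$ there is $\gamma\in\Gamma$ such that $\gamma x$ lies over $\mathrm{int}(C)$, and $d\gamma$ expands all vectors tangent to the $\alpha$-sphere at $x$ by a factor of at least $3$.*

Lengths refer to a fixed $K$-invariant Riemannian metric on $\partial X$.

*Proof.* Choose a compact set $\mathcal K$ with $\Gamma\mathcal K=\Omega_\alpha$. Let $C\subset O_\alpha$ be a compact neighbourhood of $\varpi_\alpha(\mathcal K)$.

Write $x=kP$ with $k\in K$. The points $x_n:=[k,a_no]\in\Omega_\alpha$ converge to $x$. Choose $\gamma_n$ with $\gamma_nx_n\in\mathcal K$. Since $x\notin\Omega_\alpha$, no element occurs infinitely often among the $\gamma_n$. After passing to a subsequence we have
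$$\gamma_nx_n\to z\in\mathcal K,\qquad\gamma_nx_0\to z',\qquad\gamma_nx\to z''\in\partial X\setminus\Omega\ .$$

Suppose that $z\in\partial X$. Then $z\in\Omega$, so $z\neq z''$. The point $\gamma_nx_n$ lies on the geodesic ray from $\gamma_nx_0$ to $\gamma_nx$, and negative curvature forces $z'=z$. This contradicts the properness of the action on $\Omega_\alpha$.

Thus $z$ is an interior point. Write $\gamma_nka_n=k_np_n$ with $k_n\in K$ and $p_n\in P_\alpha$. Then $p_no$ is bounded, so the $p_n$ act on $X_\alpha$ by a bounded set of isometries. We have $\gamma_nk=k_np_na_n^{-1}$, and $a_n^{-1}$ expands $T_{eP}F_\alpha$ by at least a constant times $e^n$. Take $\gamma=\gamma_n$ with $n$ large. $\Box$

Anosov subgroups provide examples. Let $\Gamma$ be torsion-free and Anosov with respect to a proper parabolic subgroup $P_\Theta$, which we may take conjugate to its opposite. Its limit set $\Lambda\subset G/P_\Theta$ is homeomorphic to the Gromov boundary $\partial\Gamma$.

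By [KLP] there exists a balanced thickening. It assigns to $z\in G/P_\Theta$, in a $G$-equivariant way, a non-empty proper closed subset $\mathrm{Th}(z)\subset\partial X$. Distinct points of $\Lambda$ have disjoint thickenings. Put
$$\Omega:=\partial X\setminus\bigcup_{z\in\Lambda}\mathrm{Th}(z)\ .$$
Remove from the maximal Satake compactification of $X$ all boundary components whose Furstenberg boundary is contained in one of the sets $\mathrm{Th}(z)$, $z\in\Lambda$. Kapovich and Leeb [KL] proved that $\Gamma$ acts properly discontinuously and cocompactly on what remains.

**Proposition 2.4** *Assume that, for all $\alpha\in\Delta$, every $\alpha$-sphere disjoint from $\Omega$ lies in a single set $\mathrm{Th}(z)$, $z\in\Lambda$. Then $\Omega\neq\emptyset$, and $(\Gamma,\Omega)$ is wall-cocompact. The assumption holds for $\alpha$ if $\partial\Gamma$ contains no topological sphere of dimension $\dim F_\alpha$. In particular, it holds for all $\alpha$ if $\Gamma$ is free.*

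*Proof.* If $\Omega$ were empty, each $\mathrm{Th}(z)$, $z\in\Lambda$, would be a union of $\alpha$-spheres for all $\alpha$. It would then be all of $\partial X$, which is false.

The manifold $G\times_{P_\alpha}\bar X_\alpha$ is the closure of a $G$-orbit in the Satake compactification. By assumption its intersection with the domain of [KL] is $\Omega_\alpha$. So $\Omega_\alpha$ is a closed invariant subset of that domain, and the first assertion follows.

The Bruhat cells of a minimal parabolic subgroup cut an $\alpha$-sphere $F$ into one point and its complement. The set $\mathrm{Th}(z)$ is a closed union of such cells. Hence it contains $F$ or meets $F$ in at most one point. Suppose that $F$ misses $\Omega$ and lies in no $\mathrm{Th}(z)$. Then the relation $x\in\mathrm{Th}(z)$ defines an injection $F\to\Lambda$. It has closed graph, so it is an embedding. $\Box$

## 3 Analytic preparations

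For $\xi=(\sigma,\lambda)\in\hat M\times\mathfrak a_{\mathbb C}^*$ let $V(\sigma_\lambda)$ be the bundle over $\partial X$ whose sections are the functions $f:G\to V_\sigma$ with
$$f(gman)=a^{\lambda-\rho}\sigma(m)^{-1}f(g)\ .$$
The principal series representation $\pi^\xi$ acts by left translations on the spaces $I^\xi_\infty\subset I^\xi\subset I^\xi_{-\infty}$ of smooth, square-integrable and distribution sections.

Let $V_B(\sigma_\lambda)$ be the induced bundle over $B$. Restriction to $\Omega$ defines a map
$$res:{}^\Gamma I^\xi_{-\infty}\to C^{-\infty}(B,V_B(\sigma_\lambda))\ .$$
For imaginary $\lambda$ the pointwise scalar product of two sections is a density. We thus have a canonical Hilbert space $L^2(B,\xi):=L^2(B,V_B(\sigma_\lambda))$. Scalar products are linear in the first variable.

Let $\Xi$ be the set of all $(\sigma,\lambda)$ such that $\lambda\in i\mathfrak a^*$ is regular, i.e., orthogonal to no root. The group $W$ acts freely on $\Xi$. The parameters with $\mathrm{Im}\,\lambda$ dominant form a fundamental domain $\Xi^+$. For $\xi\in\Xi$ the representation $\pi^\xi$ is irreducible, and $\pi^\xi\cong\pi^\eta$ if and only if $\eta\in W\xi$ (see [K], Ch. VII).

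We fix unitary intertwining operators $J_w:I^\xi\to I^{w\xi}$, measurable in $\xi$, with $J_{w'}J_w=J_{w'w}$. To obtain this relation, choose them on $\Xi^+$ and use the relation as the definition elsewhere. They preserve smooth sections and extend to distributions.

For the reflection in $\alpha\in\Delta$ we write $J_\alpha$. Up to a non-zero factor and a unitary identification of the fibres, it is the meromorphically continued Knapp–Stein integral
$$\hat J_\alpha f(g)=\int_{\bar N\cap G_\alpha}f(gw_\alpha\bar n)\,d\bar n\ ,$$
where $w_\alpha\in K\cap G_\alpha$ represents the reflection. A smooth section of $K\to G/P_\alpha$ over an open set $\omega$ identifies the part of $\partial X$ over $\omega$ with $\omega\times F_\alpha$. In such a *product chart* we have $J_\alpha=1\otimes J_\alpha^F$, with a unitary operator $J^F_\alpha$ acting on sections over $F_\alpha$.

Let $\tau$ be a finite-dimensional unitary representation of $K_\alpha$ and $t\in\mathrm{Hom}_M(V_\sigma,V_\tau)$. The Poisson transform of a distribution section $S$ over $F_\alpha$ is
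$$\mathcal P^tS(p):=\int_{K_\alpha}\tau(k)\,t\,S(pk)\,dk\ ,\qquad p\in P_\alpha\ .$$
We apply [BO], Lemmas 6.7 and 6.2, to $G_\alpha$ and the irreducible constituents of $\sigma|_{M\cap G_\alpha}$. This gives the following.

**Fact 3.1** *Let $(\sigma,\lambda)\in\Xi$, and let $S$ vanish on a non-empty open set $U\subset F_\alpha$.*

1. *If $J^F_\alpha S$ also vanishes on $U$, then $S=0$.*
2. *Locally uniformly for $k\in K_\alpha$ with $kP\in U$, as $r\to\infty$,*
$$\mathcal P^tS(ka_r)=a_r^{-\lambda-\rho}\Big(\tau(w_\alpha)\,t\,\hat J_\alpha S(k)+O(e^{-r})\Big)\ .$$
*This expansion may be differentiated in $r$.*

If $S$ belongs to a Sobolev space $\mathrm H^{-m}(F_\alpha)$, the uniform boundedness principle bounds the leading coefficient and the error constant by multiples of $\|S\|_{\mathrm H^{-m}}$.

**Lemma 3.2** *Let $\xi\in\Xi$ and $T\in I^\xi_{-\infty}$. If all $J_wT$, $w\in W$, vanish on a common non-empty open subset of $\partial X$, then $T=0$.*

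*Proof.* Let $O$ be the largest open set on which all $J_wT$ vanish. Fix $\alpha\in\Delta$. Each point of $O$ has a neighbourhood $\omega\times U\subset O$ in a product chart.

Integrate $J_wT$ against a test function on $\omega$. The result is a distribution $S$ on $F_\alpha$ vanishing on $U$. Since $J_\alpha J_wT$ vanishes on $O$, also $J^F_\alpha S$ vanishes on $U$. By Fact 3.1 we have $S=0$. So all $J_wT$ vanish on $\omega\times F_\alpha$.

Thus $O$ is a union of $\alpha$-spheres for every $\alpha$, and $O=\partial X$. $\Box$

For $\sigma=1$ we also need singular parameters. The representation $\pi^{1,\lambda}$ is irreducible for all $\lambda\in i\mathfrak a^*$ [Ko]. Hence $T\in I^{1,\lambda}_{-\infty}$ is determined by
$$E_T(g):=\int_KT(gk)\,dk\ ,$$
which is a joint eigenfunction on $X$ of at most exponential growth. The next statement combines the expansion of [BS1] with the local uniqueness theorem of [BS2]. It is used in the same form in [WW].

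**Fact 3.3** *Let $\lambda\in i\mathfrak a^*$ and $T\in I^{1,\lambda}_{-\infty}$. There are distributions $p_\mu$, $\mu\in W\lambda$, on $G$, with values in a finite-dimensional space of polynomials on $\mathfrak a$, with the following properties. For $\phi\in C_c^\infty(G)$ and $H_0\in\mathfrak a^+$,*
$$e^{\rho(H)}\int_G\phi(g)E_T(ge^H)\,dg-\sum_{\mu\in W\lambda}p_\mu(\phi,H)e^{\mu(H)}\longrightarrow0$$
*as $H\to\infty$ in a conical neighbourhood of $H_0$. If all $p_\mu$ vanish on $\tilde U$ for some non-empty open $U\subset\partial X$, then $T=0$.*

Let $\mathcal Z$ be the centre of the complex enveloping algebra $\mathcal U(\mathfrak g)$. Let $\mathcal Z_{\mathbb R}$ be its real form consisting of the formally selfadjoint elements. An element $Z\in\mathcal Z$ acts in $\pi^{\sigma,\lambda}$ by a scalar $Q^\sigma_Z(\lambda)$, which is polynomial in $\lambda$.

**Lemma 3.4** *Let $\xi=(\sigma,\lambda)\in\Xi$.*

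1. *The differentials at $\lambda$ of the polynomials $Q_Z^\sigma$, $Z\in\mathcal Z$, span $\mathfrak a_{\mathbb C}$.*
2. *If $\pi^{\sigma',\lambda'}$, $\lambda'\in\mathfrak a^*_{\mathbb C}$, has the infinitesimal character of $\pi^\xi$, then $(\sigma',\lambda')\in\Xi$. Every irreducible unitary representation with this infinitesimal character is equivalent to some $\pi^\eta$, $\eta\in\Xi$.*

*Proof.* Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$, and let $W_{\mathbb C}$ be the Weyl group of $(\mathfrak t\oplus\mathfrak a)_{\mathbb C}$ in $\mathfrak g_{\mathbb C}$. The infinitesimal character of $\pi^\xi$ is the $W_{\mathbb C}$-orbit of $\Lambda_\sigma-\lambda$, where $\Lambda_\sigma\in i\mathfrak t^*$ is regular for $\mathfrak m$.

The roots orthogonal to $\mathrm{Im}\,\lambda$ are exactly the roots of $\mathfrak m$. So $\Lambda_\sigma-\lambda$ is regular, and the basic $W_{\mathbb C}$-invariants are local coordinates near it. This gives 1.

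Suppose that $w(\Lambda_\sigma-\lambda)=\Lambda_{\sigma'}-\lambda'$ with $w\in W_{\mathbb C}$. Since $w$ preserves the real space $i\mathfrak t^*\oplus\mathfrak a^*$, we have $w\,\mathrm{Im}\,\lambda=\mathrm{Im}\,\lambda'$. Two $W_{\mathbb C}$-conjugate elements of $\mathfrak a^*$ are conjugate under some $w_1\in W_{\mathbb C}$ which preserves $\mathfrak a^*$ and acts there as an element of $W$ ([H], Ch. VII, §8). Then $w_1^{-1}w$ fixes $\mathrm{Im}\,\lambda$. It therefore lies in the Weyl group of $\mathfrak m$ and fixes $\mathfrak a^*$ pointwise. We conclude that $\lambda'\in W\lambda$.

The last assertion now follows from Casselman's subrepresentation theorem. $\Box$

## 4 Constant terms of smooth vectors

Fix $\tau\in\hat K$. Let $(\pi,\mathcal H)$ be a unitary representation of $G$, and let $\mathrm{pr}_\tau$ be the projection onto the $\tau$-isotypic subspace. For a smooth vector $v$ we define
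$$u_v(H):=e^{\rho(H)}\,\mathrm{pr}_\tau\,\pi(e^{-H})v\ ,\qquad H\in\mathfrak a\ .$$
For $m\in M$ and $a\in A$ we have
$$u_{\pi(ma)v}(H)=a^\rho\,\pi(m)\,u_v(H-\log a)\ .\tag{1}$$
In particular, the derivative of $u_v$ in the direction $H'$ is $u_{v'}$ with $v'=(\rho(H')-\pi(H'))v$.

A *regular cone* is a closed convex cone in $\mathfrak a^+\cup\{0\}$ with non-empty interior. A function on $\mathfrak a$ is *negligible* if it decays exponentially on every regular cone.

**Lemma 4.1** *Let $\mathcal V$ be a space of smooth vectors which is stable under $\mathfrak g$ and $M$. Assume that all $u_v$, $v\in\mathcal V$, grow at most polynomially on regular cones.*

1. *If $v\in\mathcal V$ and $Y\in\mathfrak n$, then $u_{\pi(Y)v}$ is negligible.*
2. *If $v\in\mathcal V$ is of $M$-type $\sigma$ and $Z\in\mathcal Z$, then $\pi(Z)u_v-Q_Z^\sigma(\partial)u_v$ is negligible.*

Here $Q(\partial)$ is the constant coefficient operator with $Q(\partial)e^\lambda=Q(\lambda)e^\lambda$.

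*Proof.* Let $Y$ lie in the root space of a positive root $\beta$. Since $Y+\theta Y\in\mathfrak k$, we obtain
$$u_{\pi(Y)v}(H)=e^{-\beta(H)}\pi(Y+\theta Y)\,u_v(H)-e^{-2\beta(H)}u_{\pi(\theta Y)v}(H)\ .$$
The operator $\pi(Y+\theta Y)$ is bounded on $\mathrm{pr}_\tau\mathcal H$. This proves 1.

There is an element $Z_0\in\mathcal Z(\mathfrak m)\otimes\mathcal U(\mathfrak a)$, commuting with $M$, such that $Z-Z_0\in\mathfrak n\,\mathcal U(\mathfrak g)$. By assertion 1 the function $\pi(Z)u_v=u_{\pi(Z)v}$ differs from $u_{\pi(Z_0)v}$ by a negligible term. By (1) we have $u_{\pi(Z_0)v}=Q(\partial)u_v$. Here $Q(\lambda)$ is the scalar by which $Z_0$ acts in the representation $ma\mapsto a^{\rho-\lambda}\sigma(m)$.

Evaluation at $e$ is an $N$-invariant $MA$-map from $I^{\sigma,\lambda}_\infty$ onto this representation. Hence $Q=Q_Z^\sigma$. $\Box$

Let $\xi\in\Xi$ and let $\mathcal M$ be a Hilbert space with trivial $G$-action. For $\eta=w\xi=(\sigma_\eta,\lambda_\eta)$ and a smooth vector $v\in\mathcal M\hat\otimes I^\xi$ put
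$$\mathrm{ev}_\eta(v):=(J_wv)(e)\in\mathcal M\otimes V_{\sigma_\eta}\ .$$

**Lemma 4.2** *There are $M$-maps $C_\eta:V_{\sigma_\eta}\to\mathrm{pr}_\tau I^\xi$, $\eta\in W\xi$, such that*
$$u_v(H)-\sum_{\eta\in W\xi}e^{\lambda_\eta(H)}(1\otimes C_\eta)\,\mathrm{ev}_\eta(v)$$
*is negligible for all smooth $v\in\mathcal M\hat\otimes I^\xi$. We have $C_\eta^*C_\eta=c(\eta)\,\mathrm{id}$. The function $c$ is continuous on $\Xi$, and $c(\eta)>0$ if $\sigma_\eta$ occurs in $\tau$.*

*Proof.* We treat $\mathcal M=\mathbb C$. All constants below are bounded by a Sobolev norm of $v$, so the general case follows by summing squares.

Harish-Chandra's estimate of the basic spherical function gives
$$\|u_v(H)\|\le C(1+|H|)^d\sup_K|v|\qquad\text{on }\mathfrak a^+\ .$$
Thus Lemma 4.1 applies to $\mathcal V=I^\xi_\infty$.

Only the finitely many $M$-types in $\tau$ contribute to $u_v$. Let $v$ be of type $\sigma'$. Consider the ideal $\mathcal I$ generated by the polynomials $Q_Z^{\sigma'}-\pi^\xi(Z)$, $Z\in\mathcal Z$. For $Q\in\mathcal I$ the function $Q(\partial)u_v$ is negligible. By Lemma 3.4, $\mathcal I$ is the full vanishing ideal of a finite set of imaginary points $\mu$.

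Let $\ell_\mu$ be Lagrange interpolation polynomials for this set. Then $u_v-\sum_\mu\ell_\mu(\partial)u_v$ is negligible, and so is the gradient of $e^{-\mu}\ell_\mu(\partial)u_v$. Integrating the gradient, we find that $u_v=\sum_\mu e^\mu\,b_\mu(v)$ up to a negligible term, with continuous linear maps $b_\mu$.

Summing over $M$-types gives such an expansion for every $v$. Its coefficients are unique. Equation (1) and Lemma 4.1, 1., therefore imply
$$b_\mu(\pi^\xi(man)v)=a^{\rho-\mu}\,\pi^\xi(m)\,b_\mu(v)\ .$$
By Frobenius reciprocity and Schur's lemma, $b_\mu$ vanishes unless $\mu=\lambda_\eta$ for some $\eta\in W\xi$. In that case $b_\mu=C_\eta\circ\mathrm{ev}_\eta$.

For $K$-finite $v$ our expansion is the constant term of an Eisenstein integral. So $C_\eta$ is Harish-Chandra's $c$-function. By his Maass–Selberg relations ([HC]; [W], Ch. 13), $c(\sigma,\lambda)$ is a positive constant times $[\tau|_M:\sigma]$, divided by the Plancherel density at $(\sigma,\lambda)$. This density is continuous and positive on $\Xi$. $\Box$

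Next we consider the right regular representation $R$ on $L^2(G)$.

**Lemma 4.3** *Let $\phi\in C_c^\infty(G)$. Then $u_\phi$ is bounded on $\mathfrak a^+$, and $u_\phi(H)$ is supported in $\mathrm{supp}(\phi)e^HK$. There is $r_0$ such that $u_\phi(H)\perp u_\phi(H')$ whenever $H,H'\in\mathfrak a^+$ and $|H-H'|>r_0$.*

*Proof.* Put $a=e^H$. Then $|u_\phi(H)(x)|\le Ca^\rho f_a(x)$, where $f_a(x):=\int_K|\phi(xka^{-1})|\,dk$. This shows the assertion about the support. On that support the Cartan projection stays within bounded distance of $H$, which gives the orthogonality.

Choose $0\le\phi'\in C_c(G)$ such that, for all $g$,
$$|\phi(g)|\le\int_{A\bar N}\phi'(gb\bar n)\,b^{-2\rho}\,db\,d\bar n\ .$$
The measure $b^{-2\rho}dk\,db\,d\bar n$ is a Haar measure of $G=KA\bar N$. The substitution $b\mapsto ab$ thus yields $\|f_a\|_\infty\le Ca^{-2\rho}$. Since $\|f_a\|_1=\|\phi\|_1$, we get $\|f_a\|_2\le Ca^{-\rho}$. $\Box$

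Periodization commutes with right translations, so $u_{\phi_\Gamma}(H)=(u_\phi(H))_\Gamma$. Lemmas 2.1 and 4.3 now give the identity on which our comparison rests.

**Corollary 4.4** *Let $U$ be wandering and $\phi\in C_c^\infty(\tilde U)$. Then for all deep $H,H'$*
$$\big(u_{\phi_\Gamma}(H),u_{\phi_\Gamma}(H')\big)_{L^2(\Gamma\backslash G)}=\big(u_\phi(H),u_\phi(H')\big)_{L^2(G)}\ .$$
*In particular, Lemma 4.1 applies to $\mathcal V=\{\phi_\Gamma\mid\phi\in C_c^\infty(\tilde U)\}$.* $\Box$

## 5 The abstract decomposition of $L^2(\Gamma\backslash G)$

We realize the multiplicity spaces as spaces of invariant distributions, following [B] and [BO], Section 8. Write
$$L^2(\Gamma\backslash G)\cong\int^\oplus_{\hat G}\mathcal M_\pi\hat\otimes V_\pi\,d\kappa(\pi)\ ,$$
where $\mathcal M_\pi\neq0$ for almost all $\pi$. We regard $Z\in\mathcal Z_{\mathbb R}$ as the selfadjoint operator of multiplication by the real scalar $\pi(Z)$. On smooth vectors it agrees with $R(Z)$.

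Let $\delta$ be the Dirac distribution at $\Gamma e$. By the Sobolev lemma it is a finite sum $\sum_iR(D_i)v_i$ with $D_i\in\mathcal U(\mathfrak g)$ and $v_i\in L^2(\Gamma\backslash G)$. It therefore has components $\delta_\pi$, which are distribution vectors of $\mathcal M_\pi\hat\otimes V_\pi$. Using a measurable family of orthonormal bases $(m_j)$ of the spaces $\mathcal M_\pi$ we write
$$\delta_\pi=\sum_jm_j\otimes T_j^\pi\ ,\qquad T_j^\pi\in V_{\pi,-\infty}\ .$$
Since $\delta$ is fixed by $R(\Gamma)$, the $T_j^\pi$ are $\Gamma$-invariant for almost all $\pi$.

For $\phi\in C_c^\infty(G)$ we have $\phi_\Gamma=R(\check\phi)\delta$, where $\check\phi(g):=\phi(g^{-1})$. Hence the components of $\phi_\Gamma$ are the smooth vectors
$$(\phi_\Gamma)_\pi=\sum_jm_j\otimes\pi(\check\phi)T_j^\pi\ .\tag{2}$$
Countably many $\phi_\Gamma$ are dense in $L^2(\Gamma\backslash G)$, so their components are dense in almost every fibre. Contraction with $\delta_\pi$ is therefore injective on the dual of $\mathcal M_\pi$. We denote its image by $\mathcal N_\pi\subset{}^\Gamma V_{\pi,-\infty}$. This is a Hilbert space with orthonormal basis $(T_j^\pi)$.

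We view $\Xi^+$ as a Borel subset of $\hat G$ and denote the corresponding subspace by $L^2(\Gamma\backslash G)_{reg}$. We extend $\kappa|_{\Xi^+}$ to a $W$-invariant measure $\kappa$ on $\Xi$. For $\xi\in\Xi^+$ we put $T_j^{w\xi}:=J_wT_j^\xi$ and $\mathcal N_{w\xi}:=J_w\mathcal N_\xi$. Thus the $J_w$ are unitary between these spaces.

Write $T(\phi):=\int_G\phi(g)T(g)\,dg$. For $\eta\in W\xi$ equation (2) gives
$$\|\mathrm{ev}_\eta((\phi_\Gamma)_\xi)\|^2=\sum_j|T_j^\eta(\phi)|^2\ .\tag{3}$$

For the trivial group we can take Harish-Chandra's Plancherel measure $\kappa_0$ [HC]. On $\Xi$ it has a positive continuous density with respect to Lebesgue measure. In this case $\mathcal N_\eta=I^\eta$, and the $T_j^\eta$ form an orthonormal basis of $I^\eta$. We denote this basis by $(e_j^\eta)$.

## 6 Wave packets and comparison with $L^2(G)$

**Proposition 6.1** *Let $U$ be wandering and $\phi\in C_c^\infty(\tilde U)$. Then, as measures on $\Xi$,*
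$$\sum_j|T_j^\eta(\phi)|^2\,d\kappa(\eta)=\sum_j|e_j^\eta(\phi)|^2\,d\kappa_0(\eta)\ .\tag{4}$$

*Proof.* We prove the identity near a given point $(\sigma,i\nu_0)\in\Xi$. Near this point both sides depend only on the $\sigma$-isotypic component of $\phi$ under $R(M)$. That component is again supported in $\tilde U$, so we assume that $\phi$ is of $M$-type $\sigma$. Choose $\tau\in\hat K$ containing $\sigma$, and put $u:=u_{\phi_\Gamma}$.

*Step 1: the choice of a dynamics.* For $Z\in\mathcal Z_{\mathbb R}$ the polynomial $q_Z(\nu):=Q_Z^\sigma(i\nu)$ is real on $\mathfrak a^*$. By Lemma 3.4 the gradients $\nabla q_Z(\nu_0)$ fill $\mathfrak a$. Fix $Z$ with $\nabla q_Z(\nu_0)\in\mathfrak a^+$. This is possible whichever chamber contains $\nu_0$.

Choose a small open ball $V$ around $\nu_0$, contained in its chamber. We take it so small that $\nabla q_Z(\bar V)$ has a compact neighbourhood $\mathcal D\subset\mathfrak a^+$. Let $\zeta\in C_c^\infty(\mathfrak a^+)$ be equal to $1$ near $\mathcal D$.

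For $f\in C_c^\infty(V)$ and $t\ge1$ we define
$$h_t(H):=\int_{\mathfrak a^*}f(\nu)\,e^{itq_Z(\nu)-i\nu(H)}\,d\nu\ ,\qquad
\Psi_t(f):=e^{-itZ}\int_{\mathfrak a}\zeta(H/t)\,h_t(H)\,u(H)\,dH\ .$$
The measures are normalized so that $\int h_t(H)e^{i\nu(H)}dH=f(\nu)e^{itq_Z(\nu)}$.

The function $h_t$ and its derivatives are uniformly bounded. For $H\notin t\mathcal D$ they are $O((t+|H|)^{-\infty})$ by non-stationary phase. Moreover, $\partial_th_t=iQ_Z^\sigma(-\partial)h_t$.

*Step 2: convergence.* We differentiate $\Psi_t(f)$ in $t$. By Corollary 4.4 and Lemma 4.1 we may replace $Zu$ by $Q_Z^\sigma(\partial)u$, with an error exponentially small in $t$. After an integration by parts, the terms in which $\zeta$ is not differentiated cancel. The other terms are supported outside $t\mathcal D$, and $u$ is bounded on regular cones. Thus $\frac d{dt}\Psi_t(f)=O(t^{-\infty})$, and
$$\Psi(f):=\lim_{t\to\infty}\Psi_t(f)$$
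exists in norm.

Let $\Psi^0(f)\in L^2(G)$ be obtained in the same way from $u_\phi$. For large $t$ only deep $H$ enter the integrals. So Corollary 4.4 gives
$$\|\Psi(f)\|=\|\Psi^0(f)\|\ .\tag{5}$$

*Step 3: the limit lies in $L^2(\Gamma\backslash G)_{reg}$.* Let $Z'\in\mathcal Z_{\mathbb R}$. The same integration by parts shows that $Z'\Psi_t(f)-\Psi_t(q_{Z'}f)\to0$. Since $Z'$ is closed, we get $Z'\Psi(f)=\Psi(q_{Z'}f)$.

The map $\Psi$ is continuous on $C_c^\infty(V)$ by the Banach–Steinhaus theorem. Differentiation in $s$ now shows that $e^{-isZ'}\Psi(e^{isq_{Z'}}f)$ is constant. We apply this to real linear combinations of generators $Z_1,\dots,Z_l$ of $\mathcal Z_{\mathbb R}$. Fourier inversion yields
$$F(Z_1,\dots,Z_l)\,\Psi(f)=\Psi\big(F(q_{Z_1},\dots,q_{Z_l})f\big)\ ,\qquad F\in C_c^\infty(\mathbb R^l)\ .$$
Hence $\Psi(f)$ is carried by representations having the infinitesimal character of some $\pi^{\sigma,i\nu}$, $\nu\in\mathrm{supp}(f)$. By Lemma 3.4 these belong to $\Xi^+$.

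*Step 4: the components of the limit.* Fix $\xi\in\Xi^+$ and put $v:=(\phi_\Gamma)_\xi$. The $\xi$-component of $u$ is $u_v$. We insert the expansion of Lemma 4.2 into the definition of $\Psi_t(f)_\xi$.

The negligible term contributes nothing in the limit. The terms with $\sigma_\eta\neq\sigma$ vanish, because $v$ is of $M$-type $\sigma$. If $\eta=(\sigma,i\nu)\in W\xi$, then $Z$ acts on the fibre by $q_Z(\nu)$. The corresponding term therefore tends to $f(\nu)(1\otimes C_\eta)\mathrm{ev}_\eta(v)$. At most one $\eta\in W\xi$ has $\nu\in V$.

A subsequence of $\Psi_t(f)$ converges to $\Psi(f)$ in almost every fibre. Step 3 and (3) thus give
$$\|\Psi(f)\|^2=\int_{\{\sigma\}\times iV}|f(\nu)|^2\,c(\eta)\sum_j|T_j^\eta(\phi)|^2\,d\kappa(\eta)\ .$$
The same formula, with the same function $c>0$, holds for the trivial group. As $f$ is arbitrary, (5) implies (4) on $\{\sigma\}\times iV$. $\Box$

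**Corollary 6.2** *The measures $\kappa$ and $\kappa_0$ on $\Xi$ have the same null sets.*

*Proof.* Fix a wandering set $U$, and let $\phi$ run through a countable dense subset of $C_c^\infty(\tilde U)$.

Let $\Xi'$ be a $\kappa_0$-null Borel set. We may assume that it is $W$-invariant. By (4), for $\kappa$-almost all $\eta\in\Xi'$ all $T_j^\eta$ vanish on $U$. Since $\kappa$ is $W$-invariant, the same holds simultaneously for all $T_j^{w\eta}=J_wT_j^\eta$. Lemma 3.2 gives $\mathcal N_\eta=0$ for $\kappa$-almost all $\eta\in\Xi'$. Hence $\kappa(\Xi')=0$.

Conversely, for each $\eta$ one of our functions $\phi$ satisfies $\sum_j|e_j^\eta(\phi)|^2>0$. So (4) shows that $\kappa$-null sets are $\kappa_0$-null. $\Box$

The walls need a separate argument.

**Proposition 6.3** *The set of all $\pi^{1,\lambda}$ with $\lambda\in i\mathfrak a^*$ singular is a $\kappa$-null set.*

*Proof.* Let $\tau$ be trivial, $U$ wandering, $\phi\in C_c^\infty(\tilde U)$, and $u:=u_{\phi_\Gamma}$. Fix $H_0\in\mathfrak a^+$. For a positive root $\beta$ let $\beta^\vee\in\mathfrak a$ be its coroot. For $n,d\in\mathbb N$ define operators on functions on $\mathfrak a$ by
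$$\mathsf A_{\beta,n}F(H):=\frac1n\int_0^nF(H+s\beta^\vee)\,ds\ ,\qquad
\mathsf M_{n,d}:=1-\prod_{\beta>0}(1-\mathsf A_{\beta,n})^d\ .$$

If $\mu(\beta^\vee)=0$, then $1-\mathsf A_{\beta,n}$ lowers the degree of the polynomial $p$ in $p\,e^\mu$. No factor raises this degree. Therefore
$$\mathsf M_{n,d}(p\,e^\mu)=p\,e^\mu\qquad\text{if $\mu$ is singular and }\deg p<d\ .\tag{6}$$

On the other hand, Lemma 4.3 and Corollary 4.4 give $\|\mathsf A_{\beta,n}u(H)\|^2\le C/n$ for $H$ deep enough, depending on $n$. The operator $\mathsf M_{n,d}$ is a linear combination of non-empty products of such averages, with coefficients independent of $n$. Hence, for fixed $H$ and all large $t$,
$$\|\mathsf M_{n,d}u(H+tH_0)\|^2\le C_d/n\ .\tag{7}$$

By (2), the component of $u(H)$ at $\pi^{1,\lambda}$ has the orthonormal coordinates
$$u_j(H)=e^{\rho(H)}\int_G\phi(g)\,E_{T_j}(ge^H)\,dg\ .$$
We average (7) over $t\in[L,2L]$ and apply Fatou's lemma twice. For $\kappa$-almost all $\pi^{1,\lambda}$ we obtain
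$$\liminf_{n\to\infty}\ \liminf_{L\to\infty}\ \frac1L\int_L^{2L}|\mathsf M_{n,d}u_j(H+tH_0)|^2\,dt=0\ .\tag{8}$$
This holds simultaneously for all $j$ and $d$, and for all $H$ and $\phi$ in countable dense sets.

Suppose that such a $\lambda$ is singular. Let $F:=\sum_\mu p_\mu(\phi,\cdot)e^\mu$ be the exponential polynomial attached to $T_j$ by Fact 3.3. For large $d$, (6) shows that $\mathsf M_{n,d}u_j-F$ tends to $0$ along the ray $H+tH_0$. So (8) holds with $F$ in place of $\mathsf M_{n,d}u_j$.

For a non-zero exponential polynomial in $t$ with imaginary exponents, the mean squares over $[L,2L]$ have a positive lower limit. It follows that $F(H)=0$ on a dense set. Thus all $p_\mu$ vanish on $\tilde U$, and $T_j=0$ by Fact 3.3. Since $\mathcal N_\pi\neq0$ almost everywhere, the proposition follows. $\Box$

## 7 Restriction and extension

By Corollary 6.2 we can rescale the scalar products of the multiplicity spaces so that $\kappa=\kappa_0$ on $\Xi$. We keep this normalization from now on.

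**Proposition 7.1** *For almost all $\xi=(\sigma,\lambda)\in\Xi$ and all $\psi\in C_c^\infty(B,V_B(\sigma_\lambda))$ we have*
$$\sum_j|(\psi,res\,T_j^\xi)|^2=\|\psi\|^2_{L^2(B,\xi)}\ .\tag{9}$$

*Proof.* Any two points of $B$ lie in the image of one wandering set, which may be disconnected. So there are countably many wandering sets $U_n$ whose images $B_n$ satisfy $\bigcup_nB_n\times B_n=B\times B$.

The two densities in (4) are continuous quadratic forms in $\phi$. Hence, for almost all $\xi$, they agree for all $n$ and all $\phi\in C_c^\infty(\tilde U_n)$. Fix such a $\xi$.

Let $\psi$ be supported in $B_n$, and lift it to $U_n$. Choose a unit vector $x\in V_\sigma$ and a function $b\in C_c^\infty(AN)$ with $\int b(an)a^{\lambda+\rho}da\,dn=1$. Put $\phi(kan):=(x,\psi(k))\,b(an)$. For every $T\in I^\xi_{-\infty}$ we have
$$T(\phi)=\int_K(x,\psi(k))\,T(k)\,dk=\frac{(T,\psi)}{\dim V_\sigma}\,x\ .$$
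Indeed, as a function of $x$ the integral is an $M$-endomorphism of $V_\sigma$ with trace $(T,\psi)$. The equality of the two densities now reads
$$\sum_j|(T_j^\xi,\psi)|^2=\sum_j|(e_j^\xi,\psi)|^2=\|\psi\|^2\ .$$
This is (9) for sections supported in $B_n$. By polarization, the corresponding sesquilinear identity holds for two sections supported in the same $B_n$.

A general $\psi$ can be cut by a fine partition of unity into pieces, any two of which are supported in a common $B_n$. This proves (9). $\Box$

**Definition 7.2** *For $\xi$ as in Proposition 7.1 the extension map is the isometry*
$$ext:L^2(B,\xi)\to\mathcal N_\xi\ ,\qquad ext\,\psi:=\sum_j(\psi,res\,T_j^\xi)\,T_j^\xi\ .$$

By construction $(ext\,\psi,T)=(\psi,res\,T)$ for $T\in\mathcal N_\xi$. So $res$ maps $\mathcal N_\xi$ to $L^2(B,\xi)$, and on $\mathcal N_\xi$ we have
$$res=ext^*\ ,\qquad res\circ ext=\mathrm{id}\ .\tag{10}$$
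Thus $ext\,\psi$ is a $\Gamma$-invariant distribution on all of $\partial X$ which restricts to $\psi$ on $\Omega$.

As in [BO] we define the scattering matrices by
$$S_w:=res\circ J_w\circ ext:L^2(B,\xi)\to L^2(B,w\xi)\ .$$
They are contractions. For $\sigma=1$ we define the Eisenstein series by
$$E(\lambda,\psi):=E_{ext\,\psi}\in C^\infty(Y)\ .$$

## 8 Invariant distributions vanishing on $\Omega$

In this section $(\Gamma,\Omega)$ is wall-cocompact. The results hold for every $\xi\in\Xi$ and use no spectral theory. Put
$$\mathcal A_\xi:=\{T\in{}^\Gamma I^\xi_{-\infty}\mid res\,J_wT\in L^2(B,w\xi)\text{ for all }w\in W\}\ .$$

**Proposition 8.1** *The map $res$ is injective on $\mathcal A_\xi$.*

The proof rests on two lemmas. In both we fix $\alpha\in\Delta$ and assume:

$(*)$ $\quad T\in{}^\Gamma I^\xi_{-\infty}$ vanishes on $\Omega$, and $J_\alpha T$ is locally square-integrable on $\Omega$.

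**Lemma 8.2** *There is $m\in\mathbb N$ such that, in product charts over $O_\alpha$, $T$ is a locally square-integrable function of the base point with values in $\mathrm H^{-m}(F_\alpha)$.*

*Proof.* Take $C$ from Lemma 2.3. Let $\mathcal E\subset I^\xi_\infty$ be the space of sections supported over $C$. Fix a finite atlas of $\partial X$ with base coordinates $y$ and fibre coordinates $x$, and a subordinate partition of unity. For $s\le m$ we use it to define the norms
$$\|\psi\|_{s,m}^2:=\sum_{|i|\le s,\ |i|+|j|\le m}\|\partial_y^i\partial_x^j\psi\|^2_{L^2}\ .$$
Fibre-preserving changes of coordinates give equivalent norms. Since $T$ has finite order, we can fix $s$ such that $T$ is continuous for $\|\cdot\|_{s,s}$. It suffices to show that $T$ is continuous on $\mathcal E$ for some norm $\|\cdot\|_{0,m}$. Indeed, this gives the assertion over $\mathrm{int}(C)$, and the $\Gamma$-translates of $\mathrm{int}(C)$ cover $O_\alpha$.

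*A transfer operator.* The part of $\partial X\setminus\Omega$ over $C$ is compact. By Lemma 2.3 it is covered by finitely many open sets $V_i$, with elements $\gamma_i\in\Gamma$, such that $\gamma_iV_i$ lies over $C$ and $\gamma_i$ expands the fibre directions on $V_i$ by at least $2$. Choose $\chi_i\in C_c^\infty(V_i)$ whose sum is $1$ near this compact set. Define
$$\mathcal L:\mathcal E\to\mathcal E\ ,\qquad\mathcal L\psi:=\sum_i\pi^\xi(\gamma_i)(\chi_i\psi)\ .$$
The section $(1-\sum_i\chi_i)\psi$ has compact support in $\Omega$. Since $T$ is invariant and vanishes on $\Omega$, we have
$$(T,\mathcal L\psi)=(T,\psi)\ .\tag{11}$$

There is a constant $C_0$ such that $\mathcal L^n\psi$ is locally a sum of at most $C_0^n$ terms $b\cdot(\psi\circ\gamma^{-1})$, with $|b|\le C_0^n$ and $\|d\gamma^{\pm1}\|\le C_0^n$. On the support of $b$ the map $\gamma^{-1}$ contracts the fibre directions by $2^{-n}$.

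Apply $m$ derivatives to such a term, at most $s$ of them in the base directions. Fibre derivatives of $\psi\circ\gamma^{-1}$ involve only fibre derivatives of $\psi$. The terms in which all $m$ derivatives fall on $\psi$ thus gain a factor $2^{-n(m-s)}$. All other terms contain at most $m-1$ derivatives of $\psi$. For $s'\in\{0,s\}$ and $m>s$ this gives
$$\|\mathcal L^n\psi\|_{s',m}\le A_m\,(C_1^{s+1}2^{s-m})^n\,\|\psi\|_{s',m}+A_{m,n}\,\|\psi\|_{s',m-1}\ ,\tag{12}$$
where $C_1$ is independent of $m$ and $n$. We fix $m>s$ with $C_1^{s+1}2^{s-m}<1$.

*An approximate identity along the fibres.* Cover $C$ by finitely many bases $\omega_l$ of product charts. We can arrange that there are non-empty open sets $U_l\subset F_\alpha$ such that $\omega_l\times U_l$ is relatively compact in $\Omega$. By Fact 3.1, 1., and the Hahn–Banach theorem, the space
$$\mathcal W_l:=C_c^\infty(U_l)+(J_\alpha^F)^{-1}C_c^\infty(U_l)$$
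is dense in the smooth sections over $F_\alpha$.

Let $\epsilon>0$. Define the Sobolev norms on $F_\alpha$ by a Laplacian. Take the projection onto sufficiently many of its eigensections $f_1,f_2,\dots$, and approximate these by sections $f_i'\in\mathcal W_l$. We obtain a finite rank operator $\Pi_l=\sum_i(\cdot,f_i)f_i'$ with
$$\|1-\Pi_l\|_{\mathrm H^j\to\mathrm H^j}\le2\ ,\qquad\|1-\Pi_l\|_{\mathrm H^j\to\mathrm H^{j-1}}\le\epsilon\ ,\qquad1\le j\le m\ .$$

Let $\vartheta_l\in C_c^\infty(\omega_l)$ have sum $1$ near $C$, and put $\Pi:=\sum_l\vartheta_l\otimes\Pi_l$. This operator preserves $\mathcal E$. For $s'\in\{0,s\}$ it satisfies
$$\|(1-\Pi)\psi\|_{s',m}\le A'\|\psi\|_{s',m}\ ,\qquad\|(1-\Pi)\psi\|_{s',m-1}\le A'\epsilon\,\|\psi\|_{s',m}\ ,\tag{13}$$
with $A'$ independent of $\epsilon$.

The pairing $(T,\Pi\psi)$ involves only the restrictions of $T$ and $J_\alpha T$ to the sets $\omega_l\times U_l$. So $(*)$ gives
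$$|(T,\Pi\psi)|\le A_\epsilon\|\psi\|_{L^2}\ .\tag{14}$$

*Iteration.* Choose first $n$ large and then $\epsilon$ small. By (12) and (13) the operator $\mathcal R:=\mathcal L^n(1-\Pi)$ then has norm at most $1/2$ for both $\|\cdot\|_{s,m}$ and $\|\cdot\|_{0,m}$. By (11) we have
$$(T,\psi)=(T,\Pi\psi)+(T,\mathcal R\psi)\ .$$
The bound in the first norm shows that $(T,\mathcal R^k\psi)\to0$. The bound in the second norm, together with (14), gives
$$|(T,\psi)|\le\sum_{k\ge0}|(T,\Pi\mathcal R^k\psi)|\le C\|\psi\|_{0,m}\ .\qquad\Box$$

**Lemma 8.3** *The distribution $J_\alpha T$ vanishes on $\Omega$.*

*Proof.* By Lemma 8.2 we can restrict $T$ to almost every $\alpha$-sphere over $O_\alpha$. These restrictions vanish on $\Omega$. Choose a unitary representation $\tau$ of $K_\alpha$ and an isometric $M$-map $t:V_\sigma\to V_\tau$. Define
$$\Phi(g):=\int_{K_\alpha}\tau(k)\,t\,T(gk)\,dk\ ,\qquad gP_\alpha\in O_\alpha\ .$$
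This function is left $\Gamma$-invariant. It satisfies
$$\Phi(gkan)=a^{\lambda-\rho}\tau(k)^{-1}\Phi(g)\ ,\qquad kan\in K_\alpha A_\alpha N_\alpha\ .$$
On each leaf $gX_\alpha$ it is a Poisson transform.

The Casimir operator of $G_\alpha$ acts on $\Phi$ by a scalar. This scalar is real because $\lambda$ is imaginary. The Casimir operator differs from the leafwise Laplacian $-\nabla^*\nabla$ by a Hermitian endomorphism. Therefore the leafwise current
$$\mathfrak j:=\mathrm{Im}(\nabla\Phi,\Phi)$$
is divergence free. It is $\Gamma$-invariant, and it transforms under $A_\alpha$ by $a^{-2\rho}$.

Choose $0\le\chi\in C_c^\infty(\Omega_\alpha)$ with $\sum_\gamma\gamma^*\chi=1$. Then $\langle d\chi,\mathfrak j\rangle$ is a density on $G/K_\alpha A_\alpha N_\alpha$. It is integrated by integrating first over the leaves $kX_\alpha$ and then over $k\in K$.

Use polar coordinates on $kX_\alpha$, with radius $r$. The derivative $\nabla\Phi$ is again a Poisson transform of $T$, and $\mathrm{supp}(\chi)$ meets $\partial X$ in a compact subset of $\Omega$. So Fact 3.1, 2., gives on $\mathrm{supp}(\chi)$
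$$|\mathfrak j|\le C\,a_r^{-2\rho}\,\|T(k\,\cdot)\|^2_{\mathrm H^{-m}}\ .$$
The sphere of radius $r$ has volume asymptotic to a multiple of $a_r^{2\rho}$. Since $\chi$ is smooth on the closed balls, its leafwise gradient decays exponentially in $r$ (compare [BO], Lemma 6.4). By Lemma 8.2 the density $\langle d\chi,\mathfrak j\rangle$ is therefore integrable. The invariance of $\mathfrak j$ yields
$$\int\langle d\chi,\mathfrak j\rangle=\sum_{\gamma}\int(\gamma^*\chi)\,\langle d\chi,\mathfrak j\rangle=\int\chi\,\Big\langle d\sum_\gamma\gamma^*\chi,\ \mathfrak j\Big\rangle=0\ .$$

We compute the same integral by Green's formula. On each leaf, the integral over the ball of radius $r$ equals the flux of $\chi\mathfrak j$ through its boundary. By Fact 3.1, 2., this flux tends to
$$-c_0\,\mathrm{Im}\,\lambda(H_\alpha)\int_{K_\alpha}\chi(kk'P)\,|\hat J_\alpha T(kk')|^2\,dk'\ ,$$
with a constant $c_0>0$. We integrate over $k$ and use $\lambda(H_\alpha)\ne0$. The result is $\int_\Omega\chi\,|J_\alpha T|^2=0$. Hence $res\,J_\alpha T=0$. $\Box$

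*Proof of Proposition 8.1.* Let $T\in\mathcal A_\xi$ with $res\,T=0$. Lemma 8.3 and induction on the length of $w$ show that all $J_wT$ vanish on $\Omega$. Now Lemma 3.2 gives $T=0$. $\Box$

## 9 The Plancherel theorem and the joint spectrum

We write $f_{reg}$ for the projection of $f$ to $L^2(\Gamma\backslash G)_{reg}$. Recall that $\kappa_0$ is Harish-Chandra's Plancherel measure.

**Theorem 9.1** *Let $\Gamma\subset G$ be a Kleinian group.*

1. *On the regular unitary principal series, $\kappa_0$ is a Plancherel measure of $L^2(\Gamma\backslash G)$. There are Hilbert spaces $\mathcal N_\xi\subset{}^\Gamma I^\xi_{-\infty}$, with orthonormal bases $(T_j^\xi)$, such that (2) induces a unitary equivalence*
$$L^2(\Gamma\backslash G)_{reg}\cong\int_{\Xi^+}^\oplus\mathcal N_\xi'\hat\otimes I^\xi\,d\kappa_0(\xi)\ .$$
2. *For almost all $\xi$ the map $ext:L^2(B,\xi)\to\mathcal N_\xi$ is an isometry with adjoint $res$.*
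3. *Let $B_0\subset B$ be any non-empty open set. For almost all $\xi$ the distributions $J_w^{-1}ext\,\psi$ span a dense subspace of $\mathcal N_\xi$, where $w\in W$ and $\psi\in L^2(B,w\xi)$ is smooth with compact support in $B_0$. Their scalar products are*
$$\big(J_w^{-1}ext\,\psi,\ J_{w'}^{-1}ext\,\psi'\big)=\big(S_{w'w^{-1}}\psi,\ \psi'\big)\ .$$
4. *The representations $L^2(\Gamma\backslash G)_{reg}$ and $L^2(G)_{reg}$ are unitarily equivalent.*

*Proof.* Assertion 1 follows from Section 5 and Corollary 6.2. Assertion 2 is (10).

If $T\in\mathcal N_\xi$ is orthogonal to the distributions in 3., then by (10) all $res\,J_wT$ vanish on $B_0$. So $T=0$ by Lemma 3.2. The formula for the scalar products follows from (10) and the unitarity of the $J_w$.

By 2. the spaces $\mathcal N_\xi$ have countably infinite dimension, as they do for the trivial group. This gives 4. $\Box$

**Theorem 9.2** *Let $(\Gamma,\Omega)$ be wall-cocompact. Then for almost all $\xi\in\Xi$ we have $\mathcal N_\xi=\mathcal A_\xi$, and $ext\,\psi$ is the unique element of $\mathcal A_\xi$ which restricts to $\psi$. The map $ext$ and the scattering matrices are unitary, and*
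$$J_w\circ ext=ext\circ S_w\ ,\qquad S_{w'}S_w=S_{w'w}\ .$$
*There is a unitary equivalence*
$$L^2(\Gamma\backslash G)_{reg}\cong\int_{\Xi^+}^\oplus L^2(B,\xi)'\hat\otimes I^\xi\,d\kappa_0(\xi)\ .$$
*In terms of Hilbert–Schmidt norms we have, for $\phi\in C_c^\infty(G)$,*
$$\|(\phi_\Gamma)_{reg}\|^2=\int_{\Xi^+}\|\pi^\xi(\check\phi)\circ ext\|_{HS}^2\,d\kappa_0(\xi)\ .$$

*Proof.* By (10) we have $\mathcal N_\xi\subset\mathcal A_\xi$ for almost all $\xi$, and $res$ maps $\mathcal N_\xi$ onto $L^2(B,\xi)$. By Proposition 8.1 it is injective on $\mathcal A_\xi$. Hence $\mathcal N_\xi=\mathcal A_\xi$, and $res$ and $ext$ are mutually inverse unitary maps. The remaining assertions follow from the definition of $S_w$, from Theorem 9.1, and from (2). $\Box$

We now pass to $K$-invariant vectors. Among the representations $\pi^{\sigma,\lambda}$ only those with $\sigma=1$ have such vectors. On these, $\kappa_0$ is a multiple of $|\mathbf c(\lambda)|^{-2}d\lambda$, where $\mathbf c$ is the spherical $c$-function.

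**Theorem 9.3** *For every Kleinian group $\Gamma\subset G$ there is a unitary equivalence of $\mathbb D(X)$-modules*
$$L^2(Y)_{temp}\cong L^2(X)\ .$$
*The tempered joint spectrum of $Y$ is thus all of $i\mathfrak a^*/W$, is purely absolutely continuous, and has infinite multiplicity.*

*If $(\Gamma,\Omega)$ is wall-cocompact, then the Eisenstein transform*
$$\mathcal Ff(\lambda):\ \psi\longmapsto\int_Yf(y)\,E(\lambda,\psi)(y)\,dy\ ,\qquad f\in C_c^\infty(Y)\ ,$$
*extends to a partial isometry of $L^2(Y)$. It has initial space $L^2(Y)_{temp}$ and maps onto*
$$\int^\oplus_{(1,\lambda)\in\Xi^+}L^2(B,V_B(1_\lambda))'\,d\kappa_0(1,\lambda)\ .$$

*Proof.* The irreducible spherical representations with imaginary parameter are the $\pi^{1,\lambda}$, $\lambda\in i\mathfrak a^*$. Each has a one-dimensional space of $K$-invariant vectors, on which $\mathbb D(X)$ acts by a character. So $L^2(Y)_{temp}$ is the direct integral of the corresponding spaces $\mathcal M_\pi$.

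By Proposition 6.3 the singular parameters can be omitted, both for $\Gamma$ and for the trivial group. The first assertion now follows from Theorem 9.1 by taking $K$-invariants.

Write $f=\phi_\Gamma$ with $\phi$ right $K$-invariant. For $T\in\mathcal N_{1,\lambda}$ the vector $\pi^{1,\lambda}(\check\phi)T$ is $K$-invariant. Its value at $e$ is $\int_G\phi\,E_T=\int_Yf\,E_T$. So the second assertion follows from Theorem 9.2. $\Box$

We end with some remarks on the scope of these theorems.

- If $L^2(\Gamma\backslash G)$ is tempered, then Theorem 9.3 describes all of $L^2(Y)$. The Laplacian then has purely absolutely continuous spectrum $[|\rho|^2,\infty)$. By [LWW], temperedness holds exactly when Quint's growth indicator of $\Gamma$ is at most $\rho$.

- Here is a wall-cocompact example with large growth. Let $\Gamma$ be a torsion-free cocompact lattice of $SO_0(n,1)$, $n\ge5$, viewed as a subgroup of $SO_0(n+2,2)$. It is Anosov with respect to the stabilizer of an isotropic line $z$. The balanced thickening of $z$ consists of the isotropic flags whose plane contains $z$. For one simple root the $\alpha$-spheres consist of the flags with a given plane, so each is contained in or disjoint from $\mathrm{Th}(z)$. For the other root they have dimension $n$ and do not embed in $\partial\Gamma=S^{n-1}$. Proposition 2.4 therefore applies to $\Gamma$ and to its small deformations. Along the ray containing the Cartan projection of $\Gamma$, the growth rate is $n-1$, while $\rho$ has the smaller value $(n+2)/2$.

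- The hypothesis $\Omega\neq\emptyset$ cannot be replaced by the Anosov property. Let $G_1=PSL(2,\mathbb R)$, and embed a torsion-free cocompact lattice of $G_1$ diagonally into $G=G_1\times G_1$. This subgroup is Anosov, so by [WW] it has wandering points in the Satake boundary and no tempered joint eigenvalues. But $L^2(\Gamma\backslash G)$ contains $L^2(\mathrm{diag}(G_1)\backslash G)\cong L^2(G_1)$. On the $K$-invariant vectors of this subspace the Laplacians of the two factors coincide. This produces tempered singular continuous spectrum, carried by the lines $\lambda_1=\pm\lambda_2$.

- Suppose that $G$ has only one conjugacy class of Cartan subgroups, for example that $G$ is complex. Then $L^2(G)_{reg}=L^2(G)$, and every irreducible tempered representation occurs in a unitary principal series. For every Kleinian group, the tempered part of $L^2(\Gamma\backslash G)$ is then the sum of a copy of $L^2(G)$ and a subrepresentation carried by singular parameters. The latter has no $K$-invariant vectors. It can be non-zero, as the example of "stable" spectrum in [BO], Section 11, shows for $SL(2,\mathbb C)$.
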